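# Gamow's law for $N$-body Schrödinger operators at two-cluster thresholds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction, examples and notation

### 1.1 Scope and results

Two point charges $Z_1,Z_2$ of the same sign, colliding with a small relative velocity $v$, come close to each other with a probability governed by the Gamow factor $e^{-2\pi\eta}$, $\eta=Z_1Z_2/v$ [Ga]. This one-body phenomenon is well understood, also for more general slowly decaying positive potentials [Ya, Na, Wa, AW].

Nuclear physics applies the same factor to composite fragments. Fusion cross-sections are written as $E^{-1}e^{-2\pi\eta}S(E)$ and extrapolated to $E=0$. Decay widths are taken proportional to $e^{-2\pi\eta}$, which is the Geiger–Nuttall law. The classical derivation [Wi] assumes that the fragments interact as point charges outside a fixed radius. For an $N$-body Hamiltonian this is false. Multipole forces couple the channels at all distances by terms that are only polynomially small, while the effect to be computed is exponentially small.

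The $N$-body problem at two-cluster thresholds was studied by Skibsted and Wang [SW]. For repulsive clusters they prove that the reaction probability tends to zero, without a rate [SW, Section 6.3]. At the lowest threshold they bound the spectral density by $e^{-b/\sqrt E}$ for some $b>0$ [SW, Section 5.2]. As they point out, that method does not reach higher thresholds, where exothermic reactions take place. We know of no earlier derivation of the Gamow factor from an $N$-body Hamiltonian.

We prove both laws, for any $N$. The threshold $\lambda_0$ in the first theorem may be embedded in the continuum of arbitrarily many other channels, and the colliding clusters may be excited or degenerate.

The precise conditions are in Section 1.2. Let $a$ be a two-cluster decomposition with threshold $\lambda_0$ of multiplicity $m_a$, and with inter-cluster potential $\gamma/|x_a|$ to leading order, $\gamma>0$. At the energy $\lambda_0+E$,
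$$2\pi\eta=\pi\gamma/\sqrt E .$$
Let $W_a^\pm$ be the Dollard wave operators of these $m_a$ channels, and let $P_a^\pm$ project onto their ranges. Define the channel densities $\delta_a^\pm$ by
$$\langle f,\varphi(H-\lambda_0)P_a^\pm f\rangle=\int\varphi(E)\,\delta_a^\pm(E)[f]\,dE .$$
Let $S_{aa}(E)$ be the fibre of $(W_a^+)^*W_a^-$. The total reaction cross-section, averaged over incoming directions and internal states, is
$$\sigma_a(E)=\frac{\pi}{m_aE}\operatorname{Tr}\big(1-S_{aa}(E)^*S_{aa}(E)\big).$$
These quantities are defined almost everywhere, and we use their continuous versions. Put $\mathcal Y=e^{-\langle x\rangle^{3/4}}L^2$.

**Theorem 1.1 (Gamow's law).** *Suppose Conditions 1.5 and 1.6, and that $\lambda_0$ is not an eigenvalue of $H$. Let $a\in\mathcal A_0$.*

1) *There are non-zero bounded forms $\delta^\pm_{a,0}$ on $\mathcal Y$ such that*
$$\lim_{E\to0_+}e^{2\pi\eta}\,\delta_a^\pm(E)[f]=\delta^\pm_{a,0}[f]\qquad\text{for all }f\in\mathcal Y .$$

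2) *There is $S_0\in[0,\infty)$ such that*
$$\sigma_a(E)=E^{-1}e^{-2\pi\eta}\,\big(S_0+o(1)\big)\qquad\text{as }E\to0_+ .$$

3) *Suppose $S_0=0$ and $\operatorname{Im}(H-\lambda_0-i0)^{-1}\ne0$. Then there is a real $Y\in C_c^\infty$ such that 2) holds for $H+\tau Y$ with $S_0>0$, for all small $\tau\neq0$.*

Part 1) is the threshold law for capture processes, in which $f$ is a transition operator applied to a bound state. Part 2) says that the astrophysical $S$-factor exists at zero energy, with all partial waves and all exit channels summed. The hypothesis on the resolvent in 3) expresses that some other channel is open at $\lambda_0$.

#### 1.1.1 Applications to threshold resonances

With Coulomb repulsion a bound state can survive at the threshold [HHS, FLS, Gr]; see [Go] for recent asymptotics of such states. We determine what happens when it is pushed into the continuum.

**Theorem 1.2 (Geiger–Nuttall law).** *Suppose Conditions 1.5 and 1.6, and that $\lambda_0=\inf\sigma(H)$ is an eigenvalue with normalized eigenfunction $\psi$. Let $H_g=H+gV'$, where $V'$ is a sum of pair potentials obeying Condition 1.5. Assume that the lowest eigenvalue $\lambda_0(g)$ of $H_g^a$ and the constant $\gamma(g)$ are the same for all $a\in\mathcal A_0$, and that*
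$$\kappa:=\langle\psi,V'\psi\rangle-\lambda_0'(0)>0 .$$
*Then there is $C_0>0$ with the following properties.*

1) *For small $g>0$ the dilated operator $H_{g,\theta}$ has exactly one eigenvalue $\lambda_0(g)+z$ with $z$ in the sector (2.1). Writing $z=E-i\Gamma/2$,*
$$E=\kappa g+\mathcal O(g^2),\qquad \Gamma=\big(C_0+o(1)\big)\,e^{-\pi\gamma(g)/\sqrt E}.$$

2) *The ground state energy is $C^\infty$ on an interval $(-g_0,0]$. Its Taylor coefficients at $g=0$ obey*
$$c_n=-\frac{C_0}{\pi}\,(2n-1)!\,\Big(\frac{\kappa}{\pi^2\gamma^2}\Big)^{n}\big(1+o(1)\big).$$

The best known example is the two-electron atom
$$H(\lambda)=-\tfrac12\Delta_1-\tfrac12\Delta_2-|x_1|^{-1}-|x_2|^{-1}+\lambda|x_1-x_2|^{-1},\qquad\lambda=1/Z .$$
Its ground state energy reaches the threshold $-\tfrac12$ at some $\lambda_c>1$, numerically $\lambda_c\approx1.09766$ [EBMD]. Stillinger [St] proposed that the energy continues analytically past $\lambda_c$ as an embedded eigenvalue. Reinhardt [Re] argued against this, and the computations of [BFHM] point to an essential singularity at $\lambda_c$.

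**Corollary 1.3.** *The ground state energy of $H(\lambda)$ is $C^\infty$ up to $\lambda_c$, and its Taylor series at $\lambda_c$ diverges. It has neither an analytic continuation through $\lambda_c$ nor a convergent Puiseux expansion there. In particular the radius of convergence of the $1/Z$ expansion is at most $\lambda_c$.*

*For $\lambda$ slightly above $\lambda_c$ the ground state becomes a resonance at a distance $E$ above the threshold, with width $(C_0+o(1))e^{-2\pi(\lambda-1)/\sqrt{2E}}$, $C_0>0$.*

In [SW, Section 5.2] it is asked whether sub-exponential time decay holds for $e^{-itH}$ in the $N$-body problem. For the contribution of the lowest threshold, and for dilation analytic vectors, the answer is yes.

**Corollary 1.4.** *In Theorem 1.1 let $\lambda_0$ be the lowest threshold. Let $f$ be a linear combination of Hermite functions, and let $\chi$ be a function of Gevrey order $3$ supported close to $\lambda_0$. Then $|\langle f,e^{-itH}\chi(H)f\rangle|\le Ce^{-c|t|^{1/3}}$.*

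We do not prove that $S_0>0$ for any particular interaction, nor that the radius in Corollary 1.3 equals $\lambda_c$. No particle statistics is imposed.

The main point of the proof is a comparison of two rates. Tunnelling out to a distance $r$ costs a factor $e^{-\mathcal O(\sqrt r)}$. We separate the slow channel from all others with an error $e^{-cr^{9/10}}$, which is therefore harmless. The slow channel is then treated by perturbing the exact Coulomb Green function in a norm containing the exact tunnelling weight.

The Feshbach–Grushin reduction is used as in [SW]. The separation uses the method of Combes and Thomas [CT] in both position and momentum, in the spirit of exponential adiabatic estimates [Ma]. Passing from widths to Taylor coefficients by a dispersion relation is classical, cf. [HaS].

### 1.2 Many-body Schrödinger operators

We consider at least three particles in $\mathbb R^3$. Either the centre of mass is removed or one particle is fixed at the origin. The configuration space $\mathbf X$ carries the mass metric, so that $H=-\Delta+V$. Here $V=\sum_bV_b$ is a sum of pair potentials, each a function of a relative position $u\in\mathbb R^3$.

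For a cluster decomposition $a$ we write $\mathbf X=\mathbf X^a\oplus\mathbf X_a$ and $H=H^a-\Delta_{x_a}+I_a$. Here $H^a$ is the sub-Hamiltonian and $I_a=\sum_{b\not\subset a}V_b$.

**Condition 1.5.** Each pair potential is real and has the form $V_b(u)=e_b|u|^{-1}+V_b^{\rm sr}(u)$. The function $\vartheta\mapsto V_b^{\rm sr}(e^\vartheta u)$ extends analytically to a strip $|\operatorname{Im}\vartheta|<\theta_0$, and is bounded by $C|u|^{-1}e^{-c|u|}$ for small $|\vartheta|$.

This covers Coulomb forces together with Yukawa or Gaussian forces. In Sections 2–4 we also allow the extra term $U=e^{-|x|^2}$ in $V$.

Let $I_a^{\rm C}$ be the Coulomb part of $I_a$. For a two-cluster decomposition, $\mathbf X_a\simeq\mathbb R^3$ and $I_a^{\rm C}=\gamma_a/|x_a|$ on $\mathbf X_a$. The constant $\gamma_a$ is a positive multiple of the product of the cluster charges.

**Condition 1.6.** The set $\mathcal A_0$ of decompositions $a$ with at least two clusters and $\lambda_0\in\sigma_{\rm pp}(H^a)$ is non-empty. Each $a\in\mathcal A_0$ has exactly two clusters, $\lambda_0$ is a discrete eigenvalue of $H^a$, and $\gamma_a>0$.

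By [De] the Dollard wave operators exist and are complete.

### 1.3 Spaces and notation

We write $\|u\|_t=\|\langle x\rangle^tu\|$, and $L^2_t$, $H^2_t$ for the corresponding spaces. We also use
$$\mathcal Y_1=e^{-\langle x\rangle^{2/3}}L^2,\qquad\|u\|_-=\|e^{-\langle x\rangle^{4/5}}u\|,\qquad\beta=9/10 .$$
Only the ordering $\frac12<\frac23<\frac34<\frac45<\beta<1$ matters. For dyadic $R\ge1$, $F_R$ is the indicator function of $\{R\le\langle x\rangle<2R\}$.

## 2. Resolvent bounds near $\lambda_0$

Fix a small $\theta>0$ and put
$$H_\theta=-e^{-2i\theta}\Delta+V(e^{i\theta}x),\qquad\mathcal R_\theta(z)=(H_\theta-\lambda_0-z)^{-1},\qquad\mathcal R=\mathcal R_0,$$
$$\mathcal Z=\{0<|z|<\rho,\ -\theta/2\le\arg z\le\pi+\theta/2\}.\tag{2.1}$$

We use the following facts from [BC].

- The spectra of $H_\theta$ and of the $H^b_\theta$ lie in the closed lower half-plane. Their real points are eigenvalues or thresholds of the undilated operators.
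- Discrete eigenvalues persist under dilation, with exponentially decaying eigenfunctions.
- $\sigma(H_\theta^b-e^{-2i\theta}\Delta_{x_b})=\sigma(H^b_\theta)+e^{-2i\theta}[0,\infty)$.

In this section $\lambda_0$ is not an eigenvalue of $H$.

**Proposition 2.1.** *For small $\rho$ the resolvent $\mathcal R_\theta(z)$ exists for $z\in\mathcal Z$. For every $t\in\mathbb R$ it is bounded from $L^2_{t+1}$ to $H^2_t$, uniformly in $z$. If $\lambda_0$ is the lowest threshold, the same holds for $\theta=0$ and $-\rho<z<0$.*

*If $H$ depends on $g$ as in Theorem 1.2, the bounds are uniform for small complex $g$, with $\lambda_0(g)$ in place of $\lambda_0$.*

*Proof.* **I.** Let $z\in\mathcal Z\cup\{0\}$, let $u$ belong to some $H^2_s$, and put $f=(H_\theta-\lambda_0-z)u$. We claim that
$$\|u\|_t\le C_t\big(\|f\|_{t+1}+\|u\|_{t-1}\big).\tag{2.2}$$
Derivatives of $u$ are controlled throughout by elliptic regularity.

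Take a partition of unity $\{j_b\}$ near infinity, indexed by the two-cluster decompositions and homogeneous of degree zero, with $I_bj_b=\mathcal O(\langle x\rangle^{-1})$. For $b\in\mathcal A_0$ let $\Pi_b$ be the Riesz projection of $H_\theta^b$ at $\lambda_0$. Otherwise let $\Pi_b=0$. The operator $H^b_\theta-e^{-2i\theta}\Delta_{x_b}-\lambda_0$ is invertible on the range of $1-\Pi_b$, and its inverse preserves polynomial weights. Hence
$$\|(1-\Pi_b)j_bu\|_t\le C(\|f\|_t+\|u\|_{t-1}).$$

For $b\in\mathcal A_0$ put $y=x_b$ and $h_\theta=-e^{-2i\theta}\Delta_y+e^{-i\theta}\gamma_b\langle y\rangle^{-1}$. By Taylor expansion and the decay of the eigenfunctions,
$$\|(h_\theta-z)\Pi_bj_bu\|_{t+1}\le C(\|f\|_{t+1}+\|u\|_{t-1}).$$
The numbers $e^{-2i\theta}$, $e^{-i\theta}\gamma_b$ and $-z$ lie in a sector of opening uniformly less than $\pi$. So for a suitable phase $\alpha$,
$$\operatorname{Re}e^{i\alpha}(h_\theta-z)\ge c\big(-\Delta_y+\langle y\rangle^{-1}+|z|\big).\tag{2.3}$$
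This inequality survives conjugation by $(M+\langle y\rangle)^s$ if $M$ is large, depending on $s$. Thus $\|v\|_t\le C\|(h_\theta-z)v\|_{t+1}$ for polynomially bounded $v$, and (2.2) follows.

**II.** By (2.2), a polynomially bounded solution of $(H_\theta-\lambda_0)u=0$ lies in every $L^2_t$. We show that it vanishes.

By compactness, the last term of (2.2) can be replaced by finitely many terms $|\langle e_i,u\rangle|$ with Hermite functions $e_i$. Apply this to $\mathcal R_\theta(i\epsilon)$ and then to its adjoint. The norm of $\mathcal R_\theta(i\epsilon):L^2_1\to L^2$ is then bounded by a constant plus finitely many of its matrix elements between Hermite functions. These are matrix elements of $\mathcal R(i\epsilon)$ between fixed vectors. They are $o(1/\epsilon)$, because $\lambda_0$ is not an eigenvalue of $H$. Since $\mathcal R_\theta(i\epsilon)u=iu/\epsilon$, we get $u=0$.

**III.** If $\|u\|_t\le C\|f\|_{t+1}$ failed along a sequence $(z,g)\to(0,0)$, then (2.2) and compactness would produce a solution excluded by Step II. Using the term $|z|$ in (2.3) we also get $|z|\,\|u\|\le C\|f\|$. The operator is invertible for $z=i\epsilon$, $g=0$, so by continuity it is invertible for all the stated parameters.

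At the lowest threshold the operators in Step I are invertible also for $\theta=0$ and $z\le0$. $\square$

**Proposition 2.2.** *For $\operatorname{Re}z\ge0$, $\operatorname{Im}z>0$ and $|z|<\rho$, the operator $\mathcal R(z):L^2_2\to H^2_{-2}$ is uniformly bounded. For $f\in L^2_2$ the function $\mathcal R(z)f\in H^2_{\rm loc}$ extends continuously to $\operatorname{Im}z=0$, including $z=0$. It is jointly continuous in $z$ and real $g$.*

*Proof.* Let $A$ be the generator of dilations, $\mathbf 1_j=\mathbf 1_{[j,j+1)}(A)$ and $K=|x|^{-1}\mathcal R(z)|x|^{-1}$. Up to a phase, $e^{-\theta A}Ke^{\theta A}$ equals $|x|^{-1}\mathcal R_\theta(z)|x|^{-1}$. This operator is uniformly bounded by Proposition 2.1, Hardy's inequality and the resolvent equation. Hence $\|\mathbf 1_jK\mathbf 1_k\|\le Ce^{\theta(j-k)}$, and each block is weakly continuous up to the boundary.

In particular the blocks of $K$ with $j\le k$ are bounded, and so are the blocks of $K^*$ with $j\ge k$. The non-negative operator $\operatorname{Im}K$ has bounded diagonal blocks, so all its blocks are bounded. Since $K=K^*+2i\operatorname{Im}K$, all blocks of $K$ are bounded. Thus $\langle A\rangle^{-1}K\langle A\rangle^{-1}$ is bounded and weakly continuous.

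The operator $\langle A\rangle|x|(H\pm i)^{-1}\langle x\rangle^{-2}$ is bounded. The resolvent equation and elliptic regularity now give the claim. $\square$

Proposition 2.2 is a version of a limiting absorption principle of [SW]. The proof of Theorem 1.1 uses analyticity of $V_b^{\rm sr}$ only through this proposition.

## 3. Reduction to a one-body problem

Fix $a\in\mathcal A_0$ and write $y=x_a$, $r=|y|$, $p=-i\nabla_y$ and $\gamma=\gamma_a$. Let $\Pi$ and $\Pi_<$ be the spectral projections of $H^a$ for $\{\lambda_0\}$ and $(-\infty,\lambda_0)$. Put $\Pi'=1-\Pi$ and
$$d=\operatorname{dist}\big(\lambda_0,\sigma(H^a)\setminus\{\lambda_0\}\big).$$
We assume $\rho<d/64$.

### 3.1 Separation of the slow channel

All cut-off functions are of Gevrey order $1/\beta$. We use two elementary facts.

**(a)** A Gevrey function of $p$ that is constant near infinity acts as a constant plus convolution with a kernel $\mathcal O(e^{-c|y|^\beta})$.

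**(b)** Suppose a function of $(x^a,y)$ is supported in $r\le CR$ and its $y$-derivatives are bounded by $C^{|\alpha|+1}\alpha!^{1/\beta}R^{-|\alpha|}$. Then it acts in momentum space as convolution with a kernel $\mathcal O(R^3e^{-c(R|\xi|)^\beta})$, uniformly in $x^a$.

Choose $\varepsilon>0$ so that the cone $|x^a|\le6\varepsilon r$ meets the collision planes of the pairs $b\not\subset a$ only at the origin. In this cone, for large $r$,
$$I_a=I_a^{\rm C}+\mathcal O(e^{-cr}),\qquad |I_a^{\rm C}-\gamma/r|\le C|x^a|/r^2 .$$
Let $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. For a large $R_1$, fixed below, put
$$j=\chi\Big(\frac{|x^a|}{\varepsilon r}\Big)\Big(1-\chi\Big(\frac r{2R_1}\Big)\Big),\qquad\tilde j=\chi\Big(\frac{|x^a|}{2\varepsilon r}\Big)\Big(1-\chi\Big(\frac r{R_1}\Big)\Big).$$
Let $\mu(p)=1$ for $p^2\le d/4$ and $\mu(p)=0$ for $p^2\ge d/3$. The operator
$$Q=j\,\mu(p)\,j$$
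selects the slow channel.

Let $T(p)\in[0,3d/4]$ be equal to $p^2$ for $p^2\le d/2$ and constant near infinity. Our model operator is
$$H_1=H^a+p^2+\Pi_<\big(T(p)-p^2\big)+\frac\gamma r\Big(\Pi+\big(1-\chi(r/R_1)\big)\Pi'\Big)+W,\qquad W=\tilde j\,\big(I_a^{\rm C}-\gamma/r\big).$$
Bounding the kinetic energy of the lower channels closes them at energies near $\lambda_0$, without changing them at small momenta.

Finally let $\mu_0(p)$ be equal to $1$ near $0$ and supported in $p^2\le d/16$. Put $f^\sharp=(1-\Pi\mu_0(p))f$.

**Lemma 3.1.** *Let $|z|<\rho$, $u\in H^2_{\rm loc}$ and $f=(H-\lambda_0-z)u$. For $D=[H,Q]$ and for $D=(H_1-H)Q$,*
$$\|F_RDu\|\le C\|\mathbf 1_{\{\langle x\rangle\ge cR\}}f^\sharp\|+Ce^{-cR^\beta}\big(\|u\|_-+\|f\|_-\big).\tag{3.1}$$

*Proof.* Call a vector an *error* if its norm is bounded by the right-hand side of (3.1). For bounded $R$ the claim follows from elliptic regularity. For large $R$, (a) and the exponential localization of $\Pi$ and $\Pi_<$ allow us to insert cut-offs to $cR\le r\le CR$ anywhere, at the cost of errors.

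**I. The collar.** Consider the set
$$\{\varepsilon r/8\le|x^a|\le5\varepsilon r,\ cR\le r\le CR\}.$$
We have $\inf\sigma_{\rm ess}(H^a)\ge\lambda_0+d$. So by Persson's formula $H\ge\lambda_0+d/2$ on functions supported in this set.

Agmon's estimate bounds the $H^1$ norm of $u$ on a smaller set of the same type. The bound is a constant times the norm of $f$ plus $e^{-cR}$ times the norm of $u$, both taken on the larger set. There $\Pi\mu_0(p)f$ is an error. Hence $u$ and $\nabla u$ are errors on the smaller set.

**II. The momentum gap.** Let $\mu_1(p)=1$ for $d/5\le p^2\le2d/5$, with support in $d/6\le p^2\le d/2$. Let $\zeta,\zeta',\zeta''$ be nested cut-offs in $y$ to $r\sim R$, and put $u'=\zeta'ju$. We claim that $\zeta\mu_1(p)u'$ is an error.

Let $I'=\zeta''\tilde jI_a^{\rm C}=\mathcal O(1/R)$. Choose $T_1(p)\in[d/16,7d/8]$, equal to $p^2$ for $d/8\le p^2\le3d/4$ and constant near infinity. The operator
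$$M=H^a+T_1(p)+I'-\lambda_0-z$$
has an inverse of norm at most $64/d$. By Step I,
$$Mu'=(T_1(p)-p^2)u'+\zeta'j\Pi\mu_0(p)f+[p^2,\zeta']ju+\text{error}.\tag{3.2}$$

Conjugate $M$ by $\exp\big(c'R^{\beta-1}\min(\operatorname{dist}(y,B),R)\big)$, where $B$ is any set and $c'$ is small. By (a) and Schur's test this changes $T_1(p)$ by $o(1)$. Alternatively conjugate by $\exp\big(c'R^\beta\min(\operatorname{dist}(p,B),1)\big)$. By (b) the conjugate of $I'$ is still $\mathcal O(1/R)$. In both cases the inverse stays bounded. Consequently $M^{-1}$ is $\mathcal O(e^{-cR^\beta})$ between sets of positions at a distance $\ge cR$, and also between sets of momenta at a fixed positive distance.

The first term on the right of (3.2) has momenta at a positive distance from $\operatorname{supp}\mu_1$. By (b) the same is true of the second, up to an error. The third is supported at a distance $\ge cR$ from $\operatorname{supp}\zeta$. This proves the claim.

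**III.** We have
$$[H,Q]=[-\Delta,j]\mu j+j\mu[-\Delta,j]+j[I_a,\mu]j .$$
The first two terms give errors by Step I and (a). In the third we may replace $I_a$ by $I'$. By (b), $[I',\mu](1-\mu_1)=\mathcal O(e^{-cR^\beta})$, so Step II applies.

Finally, $(H_1-H)Q=\Pi_<(T(p)-p^2)j\mu j+\mathcal O(e^{-cr})Q$. The first term gives an error by (b), because $T(p)-p^2$ vanishes near $\operatorname{supp}\mu$. $\square$

### 3.2 The Coulomb Green function

Let $G_E=(-\Delta_y+\gamma/r-E-i0)^{-1}$, and put
$$q_\ell=\frac{\ell(\ell+1)}{r^2}+\frac\gamma r-E,\qquad\omega_\ell=|q_\ell|^{-1/4},\qquad\Theta_\ell(r)=\int_r^\infty\sqrt{(q_\ell)_+}\,dr' .$$
Note that $\Theta_0(0)=\pi\eta$.

Let $\mathsf F_\ell$ and $\mathsf H_\ell$ be the regular and the outgoing Coulomb functions, normalized to amplitude $E^{-1/4}$ at infinity. In the $\ell$-th partial wave $G_E$ has the kernel $\mathsf F_\ell(r_<)\mathsf H_\ell(r_>)$, and $\operatorname{Im}G_E$ has the kernel $\mathsf F_\ell(r)\mathsf F_\ell(r')$.

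The functions $e^{\pi\eta}\mathsf F_\ell$ and $e^{-\pi\eta}\mathsf H_\ell$ converge locally uniformly as $E\to0$. The limits are positive multiples of $\sqrt r\,I_{2\ell+1}(2\sqrt{\gamma r})$ and $\sqrt r\,K_{2\ell+1}(2\sqrt{\gamma r})$, respectively [DLMF, Chapter 33].

**Lemma 3.2.** *There is $C$ such that for all large $R_1$, all sufficiently small $E>0$, all $\ell$ and all $r,R\ge R_1$,*
$$|\mathsf F_\ell(r)|\le C\omega_\ell e^{-\Theta_\ell(r)},\qquad|\mathsf H_\ell(r)|\le C\omega_\ell e^{\Theta_\ell(r)},\qquad\int_R^\infty r^{-2}\omega_\ell^2\,dr\le CR^{-1/2}.$$

*Proof.* Let $r_\ell\ge\gamma/E$ be the zero of $q=q_\ell$. We have $|q|\ge\gamma|r^{-1}-r_\ell^{-1}|$, which gives the last bound.

Put $\varrho=(r_\ell/E)^{1/3}$, so that $|q'(r_\ell)|\asymp\varrho^{-3}$. Consider
$$\int\big(|q''||q|^{-3/2}+|q'|^2|q|^{-5/2}\big)\,dr\quad\text{over}\quad\{r\ge R_1,\ |r-r_\ell|\ge M\varrho\}.$$
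The regions $r\le r_\ell/2$, $r_\ell/2\le r\le2r_\ell$ and $r\ge2r_\ell$ contribute $\mathcal O(R_1^{-1/2})$, $\mathcal O(M^{-3/2})$ and $\mathcal O(E^{1/2})$, uniformly in $\ell$. Fix $M$ large. Then the Liouville–Green approximation [Ol, Chapter 6] holds with relative error at most $1/10$ on both sides of the turning point.

On $|r-r_\ell|\le M\varrho$ the equation, rescaled by $\varrho$, has bounded coefficients. So its transfer matrix and the inverse matrix are bounded. This proves the bound on $\mathsf H_\ell$, and the bound on $\mathsf F_\ell$ for $r\ge r_\ell-M\varrho$.

Since $q>0$ on $(0,R_1]$, both $\mathsf F_\ell$ and $\mathsf F_\ell'$ are positive at $R_1$. Expand $\mathsf F_\ell$ in the two Liouville–Green solutions, normalized at $R_1$. The coefficient of the decreasing solution is then at most a constant times that of the increasing one. So $\mathsf F_\ell$ is bounded by a multiple of the increasing solution, and is comparable to that multiple at $r_\ell-M\varrho$. This gives the remaining bound. $\square$

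### 3.3 The effective operator

The tunnelling weight is
$$\Phi_E(r)=\Theta_0(R_1)-\Theta_0(\max(r,R_1)).$$
It obeys $|\nabla\Phi_E|\le\sqrt{\gamma/R_1}$ and $|\Phi_E(r)-\Phi_E(r')|\le2\sqrt{\gamma|r-r'|}$.

**Proposition 3.3.** *Fix $R_1$ large, and then $\rho$ small. Consider $s\in\mathcal Y_1$ with $\Pi s$ supported in $r\ge R_1$. On these vectors there are uniformly bounded operators $B_E$ with values in $\ell^2$, strongly continuous in $E\in[0,\rho)$, such that for $E>0$*
$$\operatorname{Im}\langle s,(H_1-\lambda_0-E-i0)^{-1}s\rangle=e^{-2\pi\eta}\|B_Es\|^2 .\tag{3.3}$$

*Let $\varphi$ be a normalized eigenfunction of $H^a$ at $\lambda_0$. Let $k\ge0$ be a non-zero Gevrey function supported in $[1,2]$, and put $f_R=\varphi\otimes r^{-1}k(r/R)$. Then*
$$\|B_0f_R\|\ge e^{c\sqrt R}\qquad\text{for large }R.\tag{3.4}$$

*Proof.* **I.** On the range of $\Pi'$, the operator $H_1-\lambda_0$ without its potential terms in $y$ has spectrum in $(-\infty,-d/4]\cup[d,\infty)$. Those terms are $\mathcal O(1/R_1)$. Conjugation by $e^{\Phi_E}$ changes $p^2$ by a relatively small form. By (a) and Schur's test it changes $T(p)$ by $o(1)$ as $R_1\to\infty$. So with
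$$\mathcal R'(E)=(\Pi'H_1\Pi'-\lambda_0-E)^{-1}\Pi',$$
the operator $e^{\Phi_E}\mathcal R'(E)e^{-\Phi_E}$ is uniformly bounded and strongly continuous in $E$.

The effective potential
$$W_E=\Pi W\Pi-\Pi W\mathcal R'(E)W\Pi$$
is self-adjoint and lives in $r\ge R_1$. Since $r^2W\Pi$ is bounded, the operator $\mathcal W_E=re^{\Phi_E}W_Ee^{-\Phi_E}r$ is bounded, uniformly in $R_1$ and $E$, and is strongly continuous.

**II.** On $r\ge R_1$ put $\mathcal G_E=r^{-1}e^{\Phi_E}G_Ee^{-\Phi_E}r^{-1}$. The function $\Theta_\ell-\Theta_0$ is non-negative and non-increasing. Hence Lemma 3.2 bounds the partial wave kernels of $\mathcal G_E$ by
$$C\,r^{-1}\omega_\ell(r)\,r'^{-1}\omega_\ell(r').\tag{3.5}$$
So $\|\mathcal G_E\|\le CR_1^{-1/2}$, and $1+\mathcal W_E\mathcal G_E$ is invertible by a Neumann series. Similarly
$$e^{\pi\eta}|\mathsf F_\ell|\,e^{-\Phi_E}r^{-1}\le Ce^{2\sqrt{\gamma R_1}}\,r^{-1}\omega_\ell .\tag{3.6}$$

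For each $\ell$, the kernel of $\mathcal G_E$ and the function $e^{\pi\eta}\mathsf F_\ell e^{-\Phi_E}r^{-1}$ are continuous in $L^2$ with respect to $E$, up to $E=0$. This follows from locally uniform convergence and the tail bound in Lemma 3.2. The bounds are uniform in $\ell$, so the direct sums over $\ell$ are strongly continuous.

**III.** Put
$$s_1=\Pi s-\Pi W\mathcal R'(E)s,\qquad s_2=(1+W_EG_E)^{-1}s_1 .$$
By Steps I and II, $re^{\Phi_E}s_2\in L^2$ is bounded by $C\|s\|_{\mathcal Y_1}$ and depends continuously on $E$. Define $B_Es$ to be the sequence of numbers $e^{\pi\eta}\int\mathsf F_\ell\,s_2^{\ell m}\,dr$. Here the $s_2^{\ell m}$ are the reduced partial wave components of $s_2$, for all $m_a$ internal states. Boundedness and continuity follow from (3.6).

The same estimates hold with $\Phi_E$ replaced by $0$. Together with the limiting absorption principle for $-\Delta+\gamma/r$, they justify the limit $\operatorname{Im}z\to0$ in the Feshbach formula, locally uniformly in $E>0$. As $W_E$ is self-adjoint, the left-hand side of (3.3) equals $\operatorname{Im}\langle s_2,G_Es_2\rangle$. This proves (3.3).

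**IV.** Let $E=0$ and $s=f_R$, so that $s_1=f_R$ is a non-negative $s$-wave. Put $\mathsf F=\lim e^{\pi\eta}\mathsf F_0\asymp r^{1/4}e^{2\sqrt{\gamma r}}$. The component of $B_0f_R$ belonging to $\ell=0$ and $\varphi$ is
$$\langle\mathsf F,f_R\rangle-\langle\mathsf F,W_0(1+G_0W_0)^{-1}G_0f_R\rangle .$$
By (3.5) and (3.6) the second term is at most $CR_1^{-1/2}\langle\mathsf F,f_R\rangle$. This gives (3.4). $\square$

## 4. Asymptotics of the spectral density

*Proof of Theorem 1.1 1).* By complex conjugation it suffices to consider $\delta_a^+$.

**I.** Let $\Psi$ have spectral support in $(\lambda_0,\lambda_0+\rho)$. Then
$$Qe^{-itH}\Psi-e^{-itH}P_a^\pm\Psi\to0\qquad\text{as }t\to\pm\infty .\tag{4.1}$$
There are no eigenvalues in this interval, so by asymptotic completeness we may check (4.1) channel by channel.

- In the channels of $P_a^\pm$ we have $j\to1$ and $p^2<d/4$.
- In a lower channel of $a$ we have $p^2\ge d$.
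- The higher channels of $a$, and those of all finer decompositions, are closed.
- Any other channel leaves the cone supporting $j$.

Let $\phi\in C_c^\infty((0,\rho))$ be real. From (4.1) and Plancherel's theorem in $t$,
$$\lim_{\epsilon\to0_+}\frac\epsilon\pi\int\phi(E)^2\|Q\mathcal R(E+i\epsilon)f\|^2\,dE=\|P_a^+\phi(H-\lambda_0)f\|^2 .\tag{4.2}$$
Here we used that $\phi(E)$ may be replaced by $\phi(H-\lambda_0)$ in the limit, by the spectral theorem.

**II.** Let $f\in\mathcal Y$ and $u_z=\mathcal R(z)f$, and put
$$s(z)=(H_1-\lambda_0-z)Qu_z=Qf+[H,Q]u_z+(H_1-H)Qu_z .$$
The vector $\Pi s(z)$ is supported in $r\ge R_1$. By Proposition 2.2 and Lemma 3.1, $\|s(z)\|_{\mathcal Y_1}\le C\|f\|_{\mathcal Y}$. Moreover $s(z)\in\mathcal Y_1$ is continuous up to the real axis, including $z=0$. Indeed it is continuous on each dyadic shell, and (3.1) bounds the tails uniformly.

For $z=E+i\epsilon$,
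$$\epsilon\|Qu_z\|^2=\operatorname{Im}\langle s(z),(H_1-\lambda_0-z)^{-1}s(z)\rangle .$$
Comparing with (4.2) and (3.3), we get
$$\pi\,\delta_a^+(E)[f]=e^{-2\pi\eta}\|B_Es(E)\|^2 .$$
So $e^{2\pi\eta}\delta_a^+(E)$ is uniformly bounded on $\mathcal Y$. It converges to the form $\delta^+_{a,0}[f]=\pi^{-1}\|B_0s(0)\|^2$.

**III.** Take $f=f_R$. By (a) and (b), the vectors $f_R^\sharp$ and $Qf_R-f_R$ stay bounded in $\mathcal Y$ as $R\to\infty$. By Proposition 2.2, $\|u_0\|_-=\mathcal O(R^C)$. Lemma 3.1 therefore gives $\|s(0)-f_R\|_{\mathcal Y_1}=\mathcal O(R^C)$. By (3.4), $B_0s(0)\ne0$ for large $R$. $\square$

**Remark 4.1.** Suppose $H$ depends on a real parameter $g$ as in Theorem 1.2. All objects in Sections 3 and 4 then depend continuously on $g$, and all bounds are uniform. So the limit in 1) holds jointly as $(E,g)\to(0_+,0)$, with $2\pi\eta=\pi\gamma(g)/\sqrt E$.

## 5. Applications

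### 5.1 Reaction cross-sections

*Proof of Theorem 1.1 2).* Diagonalizing the channel Hamiltonian gives, for almost every $E$, a bounded operator $\Gamma(E):\mathcal Y\to L^2(\mathbb S^2;\mathbb C^{m_a})$ with $\Gamma(E)^*\Gamma(E)=\delta_a^-(E)$. The vectors $\psi_E$ in the range of $\Gamma(E)^*$ solve $(H-\lambda_0-E)\psi_E=0$.

In particular $\psi_E=e^{-(H-\lambda_0-E)}\psi_E$. The Gaussian bounds on the heat kernel [Si] show that $e^{-\langle x\rangle^{4/5}}e^{-H}e^{\langle x\rangle^{3/4}}$ is a Hilbert–Schmidt operator. Together with part 1) this gives:
$$e^{2\pi\eta}\,e^{-\langle x\rangle^{4/5}}\,\delta_a^-(E)\,e^{-\langle x\rangle^{4/5}}\quad\text{converges in trace norm as }E\to0_+ .\tag{5.1}$$

Let $\Psi$ lie in the range of $P_a^-$, with compact spectral support in $(\lambda_0,\lambda_0+\rho)$. Write $\Psi(t)=e^{-itH}\Psi=\int e^{-it(\lambda_0+E)}\psi_E\,dE$, and put $D=i[H,Q]$. By (4.1),
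$$\|\Psi\|^2-\|P_a^+\Psi\|^2=-\int\langle\Psi(t),D\Psi(t)\rangle\,dt=-2\pi\int\sum_R\langle F_R\psi_E,F_RD\psi_E\rangle\,dE .$$
The second equality is Plancherel's theorem on each shell. The sum converges absolutely, since by Lemma 3.1
$$|\langle F_R\psi_E,F_RD\psi_E\rangle|\le Ce^{CR^{4/5}-cR^\beta}\|\psi_E\|_-^2 .\tag{5.2}$$
As $\Psi$ is arbitrary, we obtain
$$\operatorname{Tr}\big(1-S_{aa}^*S_{aa}\big)(E)=-2\pi\sum_R\operatorname{Tr}\big(F_RD\,\delta_a^-(E)F_R\big).$$

The operator $F_RDe^{-H}e^{\langle x\rangle^{4/5}}$ is bounded. So by (5.1) each term, multiplied by $e^{2\pi\eta}$, has a limit. By (5.1) and (5.2) the convergence is dominated. This proves 2), with
$$S_0=-\frac{2\pi^2}{m_a}\sum_R\operatorname{Tr}\big(F_R\,i[H,Q]\,\delta^-_{a,0}F_R\big).\qquad\square$$

*Proof of Theorem 1.1 3).* For small $\tau$, Proposition 2.2 extends to $H+\tau Y$ by a Neumann series. So 1) and 2) hold for this operator.

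Let $\mathcal T_\tau(E)$ be the block of its scattering matrix from our channels to all others. By unitarity,
$$\|\mathcal T_\tau\|_{\rm HS}^2=\operatorname{Tr}(1-S_{aa}^*S_{aa}).$$
Put $X_\tau=Y(1+\tau\mathcal R(E+i0)Y)^{-1}$ and $\delta(E)=\pi^{-1}\operatorname{Im}\mathcal R(E+i0)$. The stationary formula for the scattering matrix of the pair $(H+\tau Y,H)$ gives
$$\|\mathcal T_\tau-\mathcal T_0\|_{\rm HS}^2=4\pi^2\tau^2\operatorname{Tr}\big((\delta(E)-\delta_a^+(E))\,X_\tau\,\delta_a^-(E)\,X_\tau^*\big).$$
Multiply by $e^{2\pi\eta}$ and let $E\to0$. By (5.1) the limit is
$$4\pi^2\tau^2\Big(\operatorname{Tr}\big(\delta(0)\,Y\,\delta_{a,0}^-\,Y\big)+\mathcal O(\tau)\Big).$$

The ranges of $\delta(0)$ and $\delta^-_{a,0}$ contain non-zero solutions of $(H-\lambda_0)u=0$. By unique continuation the product of two such solutions does not vanish identically. So the last trace is positive for a suitable real $Y$. Since $e^{\pi\eta}\|\mathcal T_0\|_{\rm HS}\to0$ by assumption, the claim follows. $\square$

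### 5.2 Resonances emerging from the threshold

*Proof of Theorem 1.2.* **I.** Since $H\ge\lambda_0$, the number $\lambda_0$ is not an eigenvalue of $H+U$, where $U=e^{-|x|^2}$. We apply Sections 2–4 to $H_g+U$, and $\mathcal R_\theta$ now denotes its resolvent. Put $U_\theta=U(e^{i\theta}\cdot)$ and
$$K_\theta(z,g)=U_\theta^{1/2}\,\mathcal R_\theta(z)\,U_\theta^{1/2}.$$
For $z\in\mathcal Z$, the number $\lambda_0(g)+z$ is an eigenvalue of $H_{g,\theta}$ if and only if $1$ is an eigenvalue of the compact operator $K_\theta(z,g)$.

Each derivative in $z$ or $g$ costs only a polynomial weight. So by Proposition 2.1, $K_\theta$ is holomorphic in the interior and has bounded derivatives up to $z=0$.

For real $g$, and $z<0$ or $\operatorname{Im}z>0$, the non-zero eigenvalues of $K_\theta$ and $K_0$ coincide, with multiplicities. This persists in the limit on $[0,\rho)$. Indeed $K_0$ is norm continuous up to that interval, by Proposition 2.2 and compactness.

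We have $\mathcal R(0)U\psi=\psi$. So the self-adjoint, positivity improving operator $K_0(0,0)$ has the simple eigenvalue $1$, with eigenvector $U^{1/2}\psi$. Let $\nu(z,g)$ be the corresponding eigenvalue of $K_\theta(z,g)$. First order perturbation theory, carried out for $\theta=0$ and $z\to0_-$, gives
$$\nu(z,g)=1+\frac{z-\kappa g}{\langle\psi,U\psi\rangle}+\mathcal O(|z|^2+|g|^2).$$
Let $g\ne0$ be small with $\operatorname{Im}g\ge0$. By Rouché's theorem the equation $\nu=1$ has exactly one solution in $\mathcal Z$,
$$z(g)=\kappa g+\mathcal O(|g|^2).$$
It is holomorphic in $g$. For $g<0$, the number $\lambda_0(g)+z(g)$ is the ground state energy.

**II.** Let $g>0$ and $z(g)=E-i\Gamma/2$. Expanding $\nu$ around $z(g)$ gives
$$\operatorname{Im}\nu(E,g)=\frac\Gamma2\big(\langle\psi,U\psi\rangle^{-1}+o(1)\big).$$
On the other hand, let $e$ be a normalized eigenvector of $K_0(E+i0,g)$ for $\nu(E,g)$. Then
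$$\operatorname{Im}\nu(E,g)=\langle e,\operatorname{Im}K_0\,e\rangle=\pi\sum_{a\in\mathcal A_0}\delta_a^+(E)[U^{1/2}e],$$
because no other channels are open. Up to a phase, $e\to U^{1/2}\psi/\|U^{1/2}\psi\|$ as $g\to0$. By Remark 4.1 we obtain the formula in 1), with
$$C_0=2\pi\,\delta_0[U\psi],\qquad\delta_0=\sum_{a\in\mathcal A_0}\delta^+_{a,0}.$$

**III.** We show that $C_0>0$. Put $N(t)=\int_0^\rho e^{-tE-\pi\gamma/\sqrt E}\,dE$. By Theorem 1.1 1),
$$\delta_0[f]=\lim_{t\to\infty}N(t)^{-1}\langle f,e^{-t(H+U-\lambda_0)}f\rangle .$$
The semigroup preserves positivity. Hence $|f|\le f'$ implies $\delta_0[f]\le\delta_0[f']$. The function $U\psi$ is continuous and strictly positive, so a multiple of it dominates any given $f\in C_c^\infty$. If $\delta_0[U\psi]$ were zero, $\delta_0$ would vanish identically. This contradicts Theorem 1.1 1).

**IV.** By reflection, $z(g)$ extends to a bounded holomorphic function on a disc $|g|\le g_0$ cut along $[0,g_0]$. By Cauchy's formula,
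$$z(g)=-\frac1{2\pi}\int_0^{g_0}\frac{\Gamma(t)}{t-g}\,dt+\big(\text{a function holomorphic in }|g|<g_0\big).$$
By 1), $\Gamma(t)=(C_0+o(1))e^{-b/\sqrt t}$ with $b=\pi\gamma/\sqrt\kappa$. So $z$ is $C^\infty$ up to $g=0$ from the left. The function $\lambda_0(g)$ is analytic, and therefore
$$c_n=-\frac1{2\pi}\int_0^{g_0}\Gamma(t)\,t^{-n-1}\,dt+\mathcal O(C^n).$$
Since $\int_0^\infty e^{-b/\sqrt t}t^{-n-1}\,dt=2(2n-1)!\,b^{-2n}$, this proves 2). $\square$

*Proof of Corollary 1.3.* By [HHS], $H(\lambda_c)$ has a ground state $\psi$ at the threshold $-\frac12$. The set $\mathcal A_0$ consists of the two decompositions in which one electron is bound. For both of them $\lambda_0(g)=-\frac12$ and $\gamma=\sqrt2\,(\lambda-1)>0$. Also $\kappa=\langle\psi,|x_1-x_2|^{-1}\psi\rangle>0$. So Theorem 1.2 applies with $g=\lambda-\lambda_c$, and the Taylor series diverges.

A convergent Puiseux expansion of a function that is $C^\infty$ from one side contains only integer powers. It would therefore be a convergent Taylor series, which is impossible. The ground state energy is analytic on $[0,\lambda_c)$, so the $1/Z$ expansion cannot converge beyond $\lambda_c$. $\square$

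### 5.3 Time decay

*Proof of Corollary 1.4.* By Proposition 2.1, $H$ has no spectrum in $(\lambda_0-\rho,\lambda_0)$. Consider the density
$$n(E)=\pi^{-1}\operatorname{Im}\langle f,\mathcal R(E+i0)f\rangle .$$
It is a constant times the difference of matrix elements of $\mathcal R_\theta(E)$ and $\mathcal R_{-\theta}(E)$. So it extends to a bounded holomorphic function in $|\arg E|<\theta/2$, $|E|<\rho$.

On the real axis $n(E)=\mathcal O(e^{-c/\sqrt E})$ by Theorem 1.1. The two-constants theorem, applied on each dyadic piece of the sector, gives $n(E)=\mathcal O(e^{-c'/\sqrt{|E|}})$ for $|\arg E|\le\theta/4$. By Cauchy's estimates,
$$|n^{(k)}(E)|\le k!\,(C/E)^ke^{-c''/\sqrt E}\le C_1^{k+1}k!^3 .$$
Thus $n$, extended by zero to $E\le0$, is of Gevrey order $3$. So is $\chi(\lambda_0+E)n(E)$, and its Fourier transform is $\mathcal O(e^{-c|t|^{1/3}})$. $\square$
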